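\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{que}{Question}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Conical branched coverings]{A conical branched covering is rational exactly when it has cheap cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the topological characterization of rational maps to a class of post-critically infinite branched coverings. The class contains all topological Collet--Eckmann rational maps with non-empty Fatou set. A map in this class is conjugate to a rational map if and only if a finite weighted family of pullback rings satisfies one inequality. The inequality always holds when the Julia set can be separated by countable sets. Consequently, in every degree, a semi-hyperbolic polynomial with connected Julia set and a post-critically finite polynomial of zero core entropy are conformally matable if and only if their rays form no loop.
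\end{abstract}

\maketitle

\section{Introduction}

Thurston's theorem \cite{DH} decides which post-critically finite branched coverings of the sphere are rational maps. It is a long-standing problem to do the same when the post-critical set is infinite. Answers are known for hyperbolic, sub-hyperbolic and geometrically finite maps \cite{CT1,ZJ,CT2}, and for some maps with rotation domains \cite{Wa,Z2}. In all these results the post-critical set is finite outside the attracting, parabolic or rotation domains and their boundaries. For polynomials one also has Kiwi's realization of laminations \cite{Ki2}. For bounded degree expanding maps whose repellor is the whole sphere, Ha\"issinsky and Pilgrim \cite{HP} reduce the problem to quasisymmetric uniformization. Here we allow infinite and recurrent critical orbits in the Julia set, and assume that there is an attracting cycle.

Let $f:S^2\to S^2$ be an orientation preserving branched covering of degree $d\ge2$. We give $S^2$ the round metric of radius one and write $B(x,r)$ for its open balls. A cycle of $f$ is \emph{attracting} if a neighborhood of it carries a complex structure, compatible with the orientation, in which $f$ is holomorphic and the cycle is attracting or super-attracting. We assume throughout that $f$ has finitely many attracting cycles and at least one, and we fix these structures. Let $\Omega$ be the union of the basins and put $J=S^2\setminus\Omega$.

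\begin{defi}
The map $f$ is \emph{conical} if there is $0<r<1$ with the following property. For every $x\in J$ there are an integer $D(x)$ and times $n_j\to\infty$ such that the component $W_j$ of $f^{-n_j}(B(f^{n_j}(x),r))$ containing $x$ is simply connected, $\deg(f^{n_j}|W_j)\le D(x)$, and $\diam W_j\to0$.
\end{defi}

This property is invariant under topological conjugacy. Every rational map with non-empty Fatou set which satisfies the topological Collet--Eckmann condition is conical \cite{PRS}.

Fix such an $r$ and a finite set $Y\subset J$ for which the balls $B(y,r/8)$, $y\in Y$, cover $J$. Put $K_y=\overline{B(y,r/4)}$ and $U_y=B(y,r/2)$. A \emph{ring} of level $k\ge0$ is a pair $R=(K,U)$, where $U$ is a component of some $f^{-k}(U_y)$ and $K=U\cap f^{-k}(K_y)$. Its degree is $\deg R=\deg(f^k|U)$. Two rings are \emph{disjoint} if their sets $U\setminus K$ are disjoint. A continuum \emph{crosses} $R$ if it meets the interior of $K$ and is not contained in $\overline U$.

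\begin{defi}
A \emph{cut at} $y\in Y$ is a finite family of rings $R_i$ with weights $w_i\ge0$ such that every continuum in $J$ meeting both $K_y$ and $S^2\setminus U_y$ crosses pairwise disjoint rings of the family whose weights add up to at least $1$. The cut is \emph{cheap} if its cost $\sum_iw_i^2\deg R_i$ is less than $1$.

The set $J$ is \emph{countably separated} if, for any two disjoint compact subsets of $J$, some countable compact set $Z\subset J$ meets every continuum in $J$ which meets both.
\end{defi}

Our application is to the mating problem. Two polynomials of the same degree with connected and locally connected Julia sets are \emph{conformally matable} if their topological mating is a branched covering of a sphere and is conjugate to a rational map, by a homeomorphism which is conformal on the interiors of the filled Julia sets \cite{PM}. A \emph{ray loop} is a simple closed curve made of external rays of the formal mating and their landing points. A polynomial is \emph{semi-hyperbolic} if it has no parabolic cycle and no recurrent critical point in its Julia set.

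\begin{main}
Let $f$ be a conical branched covering.
\begin{enumerate}
\item The map $f$ is topologically conjugate to a rational map if and only if there is a cheap cut at every $y\in Y$. The conjugacy can then be chosen holomorphic near the attracting cycles.
\item If $J$ is countably separated, then $f$ is topologically conjugate to a rational map.
\end{enumerate}
In particular, let $P$ be a semi-hyperbolic polynomial with connected Julia set, and let $Q$ be a post-critically finite polynomial of the same degree with zero core entropy. Then $P$ and $Q$ are conformally matable if and only if there is no ray loop.
\end{main}

Part (1) is a positive criterion, like the one of D.~Thurston \cite{Th} for hyperbolic post-critically finite maps. For post-critically finite $P$, the mating statement comes from Park's theorem on Levy cycles \cite{Pa}. Luo \cite{Lu} proved it for geometrically finite $P$ and $Q$ with simplicial Hubbard tree, and pointed to the case where $P$ is not geometrically finite as a possible extension. Post-critically infinite quadratic matings with the basilica are treated in \cite{AY,Du}.

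Our argument loosely resembles one of Zhang \cite{Z1}. To show that Jordan matings are unobstructed, he counts the nested arcs of a curve around a marked point. The count cannot decrease under iteration, so going around a cycle compares it with itself, and only Levy cycles survive the comparison. With an infinite post-critical set we have no finite family of curves to follow. Instead we count the nested rings that a curve must cross, and compare the largest modulus $M$ in the pullback iteration with itself. A cheap cut gives $M\le\theta M+C$ with $\theta<1$, so the iteration cannot degenerate.

Three ideas are borrowed. Weighted covers as a substitute for modulus go back to Cannon \cite{Ca}. The use of cut points to make a modulus small has analogues for hyperbolic groups \cite{CP,Ha}. The rigidity step is in the spirit of \cite{HK,PR}.

The theorem does not solve the characterization problem for all maps. It says nothing about neutral cycles, Julia sets with non-conical points, or the case $J=S^2$.

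\begin{que}
If a conical map is not conjugate to a rational map, can this always be detected by an invariant family of disjoint curves?
\end{que}

\section{Examples}

We give two families of post-critically infinite matings produced by the theorem, and one example which shows that the entropy hypothesis is needed.

Let $Q$ be a post-critically finite quadratic polynomial of zero core entropy, such as a rabbit. Let $P(z)=z^2+c$ have an infinite non-recurrent critical orbit in its Julia set, with $c$ outside the limb conjugate to that of $Q$. A ray loop would consist of rational rays (see the proof of Lemma~\ref{classes}). Their landing points in $J_P$ would be repelling or pre-repelling, and not pre-critical. So the loop would persist for nearby Misiurewicz parameters, contrary to the theorem of Rees, Shishikura and Tan \cite{Sh,Ta}. Hence $P$ and $Q$ are conformally matable.

Let $Q$ be a polynomial of degree $d$ with all critical points fixed. Let $P(z)=z^d+c$ have an infinite non-recurrent critical orbit in its Julia set. The Hubbard tree of $Q$ has zero entropy, and every ray pair of $Q$ is eventually mapped to a pair of fixed rays. The fixed rays of $P$ land at distinct points, none of which is post-critical. So every ray class is a star, and $P$ and $Q$ are conformally matable.

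Shishikura and Tan \cite{ST} found two post-critically finite cubic polynomials whose topological mating is a branched covering of the sphere with a Thurston obstruction. Thus the absence of ray loops is not enough for an arbitrary $Q$.

\section{Proof of the main theorem}

We write $\mathbb D_s=\{|z|<s\}$, $\mathbb D=\mathbb D_1$, and $\Delta(z,\rho)$ for Euclidean disks. For the modulus of path families see \cite{Va}. We use the following standard fact.

\smallskip
\noindent(L) For disjoint continua in $\widehat{\mathbb C}$ of spherical diameter at least $\epsilon$, the modulus of the paths joining them is bounded below by some $c(\epsilon)>0$. For fixed $\epsilon$ it tends to infinity as their distance tends to zero.
\smallskip

Until Lemma~\ref{classes}, $f$ is conical. We begin with the counting of nested rings.

\begin{lema}\label{nest}
Let $x\in J$, let $W$ be a neighborhood of $x$, and let $N\ge1$. There are rings $(K_i,U_i)$, $1\le i\le N$, of degree at most $D(x)$, with
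$$\overline{U_1}\subset W,\qquad \overline{U_{i+1}}\subset\operatorname{int}K_i,\qquad x\in\operatorname{int}K_N.$$
\end{lema}

\begin{proof}
For each $j$ choose $y\in Y$ with $f^{n_j}(x)\in B(y,r/8)$, and take the ring $(K,U)$ of level $n_j$ over $U_y$ with $x\in U$. Then $x\in\operatorname{int}K$. Since $U_y\subset B(f^{n_j}(x),5r/8)$, we have $U\subset W_j$. So these rings have degree at most $D(x)$ and shrink to $x$. Choose $N$ of them successively.
\end{proof}

\begin{cor}\label{count}
If $J$ is countably separated, there is a cheap cut at every $y\in Y$.
\end{cor}

\begin{proof}
Let $Z=\{x_1,x_2,\dots\}$ be a countable compact set for the pair $J\cap K_y$ and $J\setminus U_y$. Apply Lemma~\ref{nest} at $x_m$, with $\diam W<r/4$ and $N=N_m>2^mD(x_m)$. Give each of these rings the weight $1/N_m$. Their total cost is at most $D(x_m)/N_m<2^{-m}$. Finitely many of the innermost sets $\operatorname{int}K_{N_m}$ cover $Z$, and we keep only those nests.

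A continuum in $J$ meeting $K_y$ and $S^2\setminus U_y$ meets $Z$ and has diameter at least $r/4$. It therefore crosses every ring of one of the nests. These rings are pairwise disjoint and have total weight $1$.
\end{proof}

So part (2) follows from part (1). To prove part (1) we set up the pullback iteration.

Choose a union $A$ of small open disks around the attracting periodic points, with disjoint closures and $f(\overline A)\subset A$. Choose an orientation preserving homeomorphism $\phi_0:S^2\to\widehat{\mathbb C}$ which is holomorphic on $A$. By the uniformization theorem there are orientation preserving homeomorphisms $\phi_n$, $n\ge1$, such that $\phi_{n-1}\circ f\circ\phi_n^{-1}$ is rational. We normalize all $\phi_n$ so that three fixed points of $S^2$ go to $0,1,\infty$. The point $a$ sent to $\infty$ is taken in $A$.

Let $\tau_n$ be the complex structure on $S^2$ defined by $\phi_n$. Then $f^k:(S^2,\tau_n)\to(S^2,\tau_{n-k})$ is holomorphic. By induction all $\tau_n$ agree on $A$, and hence
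\begin{equation}\label{stable}
\tau_n=\tau_k\quad\text{on }f^{-k}(A)\quad\text{for }n\ge k.
\end{equation}
Every compact subset of $\Omega$ lies in some $f^{-k}(A)$.

Let $\mu_n(y)<\infty$ be the $\tau_n$-modulus of the paths joining the two boundary circles of the annulus $U_y\setminus K_y$. Put
$$M_n=\max\{\mu_m(y):m\le n,\ y\in Y\}.$$
Let $R=(K,U)$ be a ring of level $k\le n$ over $U_y$. Pull back the extremal metric for $\mu_{n-k}(y)$ by $f^k|U$, and extend it by zero. This gives a $\tau_n$-conformal metric $\rho_R$, supported on $U\setminus K$. Every path crossing $R$ has $\rho_R$-length at least $1$, and
\begin{equation}\label{ringarea}
\area(\rho_R)\le M_n\deg R.
\end{equation}

\begin{lema}\label{bound}
If there is a cheap cut at every $y\in Y$, then $M=\sup_nM_n<\infty$.
\end{lema}

\begin{proof}
Let $\theta<1$ be the largest of the costs. Fix $y$ and its cut $(R_i,w_i)$. Crossing a ring is an open condition in the Hausdorff topology, and the space of continua is compact. So there is $\eta>0$ such that the defining property of the cut holds for all continua in the $\eta$-neighborhood of $J$.

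The set $E=\{x:\dist(x,J)\ge\eta/2\}$ is compact in $\Omega$, so it lies in some $f^{-k}(A)$. A path across $U_y\setminus K_y$ which is not contained in the $\eta$-neighborhood of $J$ has a subpath in $E$ of diameter at least $\min(\eta/2,r/8)$. Let $\rho_E$ be a large multiple of the $\phi_k$-pullback of the spherical metric, restricted to $E$, so that all such subpaths have length at least $1$. By (\ref{stable}), $\rho_E$ is conformal for every $\tau_n$ with $n\ge k$, and its area does not depend on $n$.

For $n$ larger than $k$ and the levels of all the $R_i$, put
$$\rho=\max\big(\rho_E,\ \max_iw_i\rho_{R_i}\big).$$
Every path across $U_y\setminus K_y$ has $\rho$-length at least $1$. Indeed, either it has a subpath as above, or it crosses pairwise disjoint rings of total weight at least $1$, and the lengths inside disjoint rings add. By (\ref{ringarea}),
$$\mu_n(y)\le\area(\rho)\le\theta M_n+\area(\rho_E).$$
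Since $Y$ is finite, there are $n_0$ and $C$ with $\mu_n(y)\le\theta M_n+C$ for all $n\ge n_0$ and all $y$. As $M_n$ is non-decreasing, $M_n\le\max(M_{n_0},C/(1-\theta))$.
\end{proof}

\begin{lema}\label{compact}
If $M<\infty$, the sequence $(\phi_n)$ is equicontinuous, and each of its limits is a homeomorphism.
\end{lema}

\begin{proof}
Let $x\in S^2$, let $W$ be an open neighborhood of $x$, and let $\epsilon>0$. We claim that $x$ has a closed disk neighborhood $V\subset W$ such that the paths from $V$ to $S^2\setminus W$ have $\tau_n$-modulus less than $\epsilon$ for all large $n$. For $x\in\Omega$ this follows from (\ref{stable}). For $x\in J$, take the rings $R_i$ of Lemma~\ref{nest} and $V\subset\operatorname{int}K_N$. The metric $\frac1N\sum\rho_{R_i}$ is admissible and has area at most $MD(x)/N$. This proves the claim.

Take for $W$ a small disk whose complement contains two of the three normalizing points. Then (L) shows that $\phi_n(V)$ is small when $\epsilon$ is small. This is equicontinuity at $x$.

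Now let $E,E'$ be disjoint compact sets. Cover $E$ by finitely many disks $V$ from the claim, with $W=S^2\setminus E'$. By subadditivity, the $\tau_n$-modulus of the paths joining $E$ and $E'$ is bounded in $n$.

Suppose a limit $\phi$ satisfies $\phi(x)=\phi(x')$ with $x\ne x'$. Two of the normalizing points are not sent to $\phi(x)$. Join them to $x$ and $x'$ by disjoint arcs $E$ and $E'$. Along the subsequence, $\phi_n(E)$ and $\phi_n(E')$ have diameters bounded below and distance tending to zero. This contradicts (L). So $\phi$ is injective, and hence a homeomorphism.
\end{proof}

Call a set $\mathcal K$ of orientation preserving homeomorphisms $S^2\to\widehat{\mathbb C}$ \emph{admissible} if
\begin{itemize}
\item it is compact in the uniform topology, and its elements send $a$ to $\infty$;
\item for each $\phi\in\mathcal K$ and $k\ge0$ there is $\phi^{(k)}\in\mathcal K$ such that $\phi^{(k)}\circ f^k\circ\phi^{-1}$ is rational.
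\end{itemize}
For $x\in J$ and $0<t<r$, let $V_j(t)$ be the component of $f^{-n_j}(B(f^{n_j}(x),t))$ containing $x$.

\begin{lema}\label{shape}
Let $\mathcal K$ be admissible and $\phi\in\mathcal K$. For each $x\in J$ there are numbers $\lambda_j\to0$ such that, for large $j$ and $0<t<r$,
$$\Delta(\phi(x),\alpha(t)\lambda_j)\subset\phi(V_j(t))\subset\Delta(\phi(x),\beta(t)\lambda_j).$$
The positive functions $\alpha,\beta$ depend only on $\mathcal K$ and $D(x)$, and $\beta(t)\to0$ as $t\to0$. Moreover, $\phi(J)$ has zero area.
\end{lema}

\begin{proof}
For large $j$ we have $a\notin W_j$. Let $G_j:(\mathbb D,0)\to(\phi(W_j),\phi(x))$ be a Riemann map, and put $\lambda_j=|G_j'(0)|$. Write $z_j=f^{n_j}(x)$. Let $T_j:(B(z_j,r),z_j)\to(\mathbb D,0)$ be $\phi^{(n_j)}$ followed by a conformal isomorphism. Then
$$b_j=T_j\circ f^{n_j}\circ\phi^{-1}\circ G_j$$
is a Blaschke product of degree at most $D(x)$ fixing $0$. By the compactness of $\mathcal K$ and Carath\'eodory's kernel theorem, there are $0<s(t)\le s'(t)<1$, depending only on $\mathcal K$, with $s'(t)\to0$ as $t\to0$ and
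$$\mathbb D_{s(t)}\subset T_j(B(z_j,t))\subset\mathbb D_{s'(t)}.$$

Any sequence of Blaschke products $b$ of degree at most $D$ fixing $0$ has a subsequence converging on $\mathbb D$ to a non-constant finite Blaschke product. It follows that the component of $b^{-1}(\mathbb D_s)$ containing $0$ lies in $\mathbb D_{\omega(s)}$. Here $\omega(s)<1$ depends only on $s$ and $D$, and $\omega(s)\to0$ as $s\to0$. Together with the Schwarz lemma this gives
$$\mathbb D_{s(t)}\subset G_j^{-1}(\phi(V_j(t)))\subset\mathbb D_{\omega(s'(t))}.$$
The first assertion follows from Koebe's theorem.

Next we show that $J$ has no interior. On $\phi(\operatorname{int}J)$, the rational map $\phi^{(k)}\circ f^k\circ\phi^{-1}$ omits $\phi^{(k)}(A)$, which contains a disk of radius independent of $k$. So these maps are equicontinuous there. But for $x\in\operatorname{int}J$ they send the shrinking sets $\phi(W_j)$ onto sets of diameter bounded below. So $\operatorname{int}J=\emptyset$.

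By compactness, every $B(z_j,r/2)$ now contains a ball in $\Omega$ of a fixed radius. The $T_j$-image of this ball contains a hyperbolic disk of definite radius. The center of that disk has a $b_j$-preimage in $G_j^{-1}(\phi(V_j(r/2)))$. By the Schwarz lemma, the hyperbolic disk of the same radius about this preimage is mapped into it. By Koebe's theorem, $\phi(\Omega)$ contains a disk of radius $c\lambda_j$ within distance $C\lambda_j$ of $\phi(x)$, with $c,C>0$ independent of $j$. So $\phi(J)$ has no Lebesgue density point.
\end{proof}

We shall use the following consequence of Besicovitch's covering theorem twice. Put $E_D=\{\phi(x):x\in J,\ D(x)=D\}$.

\smallskip
\noindent(B) Suppose each point of $E_D$ is the center of arbitrarily small disks from a given family. Then countably many of these disks cover $E_D$, have overlap bounded by an absolute constant, and lie in a neighborhood of $\phi(J)$ of arbitrarily small area.

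\begin{lema}\label{rigid}
Let $\mathcal K$ be admissible and $\phi,\phi'\in\mathcal K$. If $h=\phi'\circ\phi^{-1}$ is holomorphic on $\phi(\Omega)$, then $h$ is a M\"obius map.
\end{lema}

\begin{proof}
Let $x\in J$ with $D(x)=D$, and choose $t$ with $\beta(t)<\alpha(r/2)$. The disk $\Delta=\Delta(\phi(x),\alpha(r/2)\lambda_j)$ lies between $\phi(V_j(t))$ and $\phi(V_j(r/2))$. So $h(\Delta)$ lies between $\phi'(V_j(t))$ and $\phi'(V_j(r/2))$. Lemma~\ref{shape}, applied to $\phi'$, gives
$$(\diam h(\Delta))^2\le C_D\area h(\Delta).$$

Cover $E_D$ by such disks as in (B), all inside one bounded neighborhood of $\phi(J)$. Then $\sum(\diam h(\Delta))^2$ is bounded in terms of $D$, while $\sum(\diam\Delta)^2$ is as small as we like. Given $\epsilon>0$, the Cauchy--Schwarz inequality therefore lets us arrange that $\sum\diam\Delta\cdot\diam h(\Delta)<\epsilon2^{-D}$. Taking the union over $D$ gives a cover of $\phi(J)$ for which this sum is less than $\epsilon$.

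Let $L_v$ be the horizontal line at height $v$. We have
$$\int\sum_{\Delta\cap L_v\ne\emptyset}\diam h(\Delta)\,dv<\epsilon.$$
Since $\epsilon$ is arbitrary, $h(\phi(J)\cap L_v)$ has zero length for almost every $v$.

Off $\phi(J)$ the map $h$ is conformal and injective, so $|h'|^2$ is integrable on bounded sets. Thus, on almost every $L_v$, the function $|h'|$ is locally integrable and
$$|h(z)-h(w)|\le\int_{[z,w]\setminus\phi(J)}|h'|.$$
The same holds for vertical lines. So $h$ is absolutely continuous on almost all lines and has locally square integrable derivatives. As $\phi(J)$ has zero area, $\bar\partial h=0$ almost everywhere. By Weyl's lemma, $h$ is conformal.
\end{proof}

Now we prove part (1). Suppose first that there are cheap cuts. Let $\mathcal K$ be the set of all subsequential limits of $(\phi_n)$. By Lemmas~\ref{bound} and \ref{compact}, it is a non-empty compact set of homeomorphisms. It is admissible: if $\phi_n\to\phi$ along a subsequence, take for $\phi^{(k)}$ a limit of the corresponding maps $\phi_{n-k}$.

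By (\ref{stable}), any two elements of $\mathcal K$ define the same complex structure on $\Omega$. By Lemma~\ref{rigid} and the normalization, they are equal. So $\phi_n$ converges to a homeomorphism $\phi$, and $\phi\circ f\circ\phi^{-1}$ is rational. The map $\phi$ is holomorphic on $A$.

Conversely, suppose that $\phi\circ f\circ\phi^{-1}$ is rational. We may assume that $\phi$ preserves orientation and $\phi(a)=\infty$. Then $\{\phi\}$ is admissible. Fix $y\in Y$. If $J\subset U_y$, the empty family is a cheap cut. Otherwise let $\ell>0$ be the distance between $\phi(J\cap K_y)$ and $\phi(J\setminus U_y)$.

Let $x\in J$ with $D(x)=D$. The ring $(K,U)$ of level $n_j$ chosen in the proof of Lemma~\ref{nest} satisfies $V_j(r/8)\subset\operatorname{int}K$ and $U\subset V_j(5r/8)$. So Lemma~\ref{shape} gives arbitrarily small radii $\rho$, and rings of degree at most $D$, with
$$\Delta(\phi(x),\rho)\subset\phi(\operatorname{int}K),\qquad\phi(U)\subset\Delta(\phi(x),H_D\rho),\qquad2H_D\rho<\ell,$$
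where $H_D$ depends only on $D$. Give such a ring the weight $6H_D\rho/\ell$. By (B), we can cover $E_D$ by inner disks whose rings have total cost less than $2^{-D}$. Take the union over $D$ and keep a finite subcover of $\phi(J)$. The total cost is less than $1$.

Let $X\subset J$ be a continuum meeting $K_y$ and $S^2\setminus U_y$. Consider the rings whose inner disks meet $\phi(X)$. Since $\diam\phi(X)\ge\ell$, all of them are crossed by $X$. By Vitali's lemma, some subfamily has pairwise disjoint outer disks whose triples cover $\phi(X)$. As $X$ is connected, $\sum6H_D\rho\ge\ell$ over this subfamily. So we have a cheap cut, and parts (1) and (2) are proved.

\medskip

It remains to treat matings. Let $P$ and $Q$ be as in the Main Theorem, of degree $d$, and let $F:S^2\to S^2$ be their formal mating. We recall three facts.
\begin{itemize}
\item Both polynomials are semi-hyperbolic. So their Julia sets are locally connected, and all periodic points in them are repelling. For a sufficiently small disk centered on the Julia set, all components of its iterated preimages are as small as we like, and their diameters tend to zero uniformly \cite{CJY}.
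\item Finitely many rays land at each Julia point. If one of them is periodic, then all are periodic with the same period \cite{Ki1,Or}.
\item There is a finite set of periodic points into which every point of $J_Q$ with at least two rays is eventually mapped. Indeed, such a point eventually enters the Hubbard tree. The Julia points of the tree are coded by a subshift of finite type of zero entropy. This subshift has finitely many cycles, and all its points are eventually periodic.
\end{itemize}

A \emph{ray class} is a graph whose edges are the rays of $F$ and whose vertices are their landing points. The map $F$ sends each class onto a class.

\begin{lema}\label{classes}
If there is a ray loop, the topological mating is not a sphere. If there is none, it is a branched covering $f$ of a sphere, no critical point of $F$ in $J_P\cup J_Q$ becomes recurrent for $f$, and the set $J$ of $f$ is countably separated.
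\end{lema}

\begin{proof}
Call a class \emph{special} if it contains a point of $J_Q$ with at least two rays. Every other class is a finite star with one vertex in $J_P$. There are countably many special classes, and all their rays are rational. A ray loop lies in a special class, and both sides of the loop contain irrational rays. So the image of that class separates the quotient, which is then not a sphere.

Suppose now that there is no loop, so that all classes are trees. A class containing a periodic ray consists of periodic rays of one period. It is therefore finite and contains no critical point. Hence a class of rational rays which contains a critical point is not periodic, and the orbit of a special class meets at most $2d-2$ classes containing critical points. On any other class $F$ is a locally injective map between trees, and so is injective. Every special class is eventually mapped onto one of finitely many periodic classes. It follows that the number of rays in a special class is bounded.

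Thus any two equivalent points are joined by a bounded number of rays, so the ray equivalence is closed. Its classes are finite trees. By Moore's theorem the quotient is a sphere, and $F$ descends to a branched covering $f$ \cite{PM}. Let $\pi$ be the quotient map. The attracting cycles of $f$ are those of $P$ and $Q$ in their filled Julia sets, and $J=\pi(J_P)$.

Let $c\in J_P\cup J_Q$ be a critical point. If $c$ is preperiodic, we have just seen that $\pi(c)$ is strictly preperiodic. Otherwise $c\in J_P$, and $c$ is the only point of $J_P$ in its class. Recurrence of $\pi(c)$ would then imply recurrence of $c$.

Finally, any two points of $J_P$ are separated in $J_P$ by at most two points. One takes either a Julia point in the interior of the regulated arc between them, or two points on the boundary of the Fatou component containing that interior. Let $E,E'\subset J$ be disjoint compact sets. By compactness, $J_P=X\cup X'$ with $X,X'$ closed, $X\cap X'$ finite, $X'\cap\pi^{-1}(E)=\emptyset$ and $X\cap\pi^{-1}(E')=\emptyset$. Every continuum in $J$ meeting $E$ and $E'$ meets the compact set $Z=\pi(X)\cap\pi(X')$. Each point of $Z$ comes from $X\cap X'$ or from a special class. So $Z$ is countable.
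\end{proof}

\begin{lema}\label{conical}
If there is no ray loop, the topological mating $f$ is conical.
\end{lema}

\begin{proof}
By Lemma~\ref{classes} we can choose $\delta>0$ with the following properties.
\begin{enumerate}
\item[(a)] Let $c$ be a critical point of $F$. If $\pi(c)\notin J$, then $\dist(\pi(c),J)>\delta$. If $\pi(c)\in J$, then $\dist(f^k(\pi(c)),\pi(c))>\delta$ for all $k\ge1$.
\item[(b)] Every set of diameter less than $\delta$ lies in a Jordan domain whose $f$-preimage is a disjoint union of Jordan domains.
\end{enumerate}
Since $\pi$ is monotone, it pulls Jordan domains back to simply connected domains. For a proper branched covering between simply connected domains, the preimage of a simply connected subdomain has simply connected components. So (b) shows that the components of $F^{-1}(U)$ are simply connected whenever $U$ is a simply connected domain with $\diam\pi(U)<\delta$. The corresponding statement holds for $f$.

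Fix $z\in J$. The class $\pi^{-1}(z)$ is a tree with, say, $s$ rays. Put $L=(2s+1)d^{2d-1}$. Take a thin simply connected neighborhood $U_0$ of this tree, made of $2s+1$ connected open pieces: a small disk at each vertex and a thin strip along each ray.

If $U_0$ is thin enough, every component of every iterated preimage of a piece has $\pi$-image of diameter less than $\delta/L$, and these diameters tend to zero uniformly. For the disks this is the first fact recalled above, together with the uniform continuity of $\pi$. For the strips it holds because the range of angles is divided by $d$ at each step, and $\pi$ collapses each ray to a point depending continuously on its angle.

Let $U_j$ be a component of $F^{-1}(U_{j-1})$ for $j\ge1$. We show by induction that $U_j$ is simply connected, $\diam\pi(U_j)<\delta$, and $\deg(F^j|U_j)\le d^{2d-2}$. Assume this for smaller indices. Then $U_j$ is simply connected and $\deg(F^j|U_j)\le d^{2d-1}$. So $U_j$ is a connected union of at most $L$ components of preimages of pieces, and $\diam\pi(U_j)<\delta$.

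Each $\pi(U_i)$ meets $J$. By (a), the sets $U_1,\dots,U_j$ contain no critical point from $\pi^{-1}(\Omega)$, and no critical point lies in two of them. A step $U_i\to U_{i-1}$ without critical points has degree one. Hence $\deg(F^j|U_j)\le d^{2d-2}$, which completes the induction. The same count of pieces shows that $\diam\pi(U_j)\to0$ uniformly.

Let $B$ be a ball with $\pi^{-1}(B)\subset U_0$, and let $W$ be a component of $f^{-n}(B)$. The connected set $\pi^{-1}(W)$ lies in some $U_n$. So $\diam W<\delta$, the diameters tend to zero uniformly in $n$, and $\deg(f^n|W)\le d^{2d-2}$. By (b) and induction, $W$ is simply connected. By compactness of $J$ there is $r>0$ such that each ball of radius $r$ centered in $J$ is such a ball $B$ for some $z$. So $f$ is conical.
\end{proof}

By Lemmas~\ref{classes} and \ref{conical}, part (2) applies to the topological mating when there is no ray loop. We use the complex structures of $P$ and $Q$ near the attracting cycles. The conjugacy is then holomorphic near these cycles, and by pulling back it is conformal on the interiors of both filled Julia sets. So $P$ and $Q$ are conformally matable. The converse is the first assertion of Lemma~\ref{classes}. This proves the Main Theorem. \qed

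\end{document}
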